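\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\begin{document}
\title{Sharp bounds for the Gaussian density of K\"ahler-Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete K\"ahler-Ricci shrinker containing a compact subvariety of dimension $k$ has Gaussian density at most that of $\mathbb{CP}^k\times\mathbb C^{n-k}$, and that this product is the only extremal. No curvature bound is assumed. As an application, the largest density of a non-flat K\"ahler-Ricci shrinker is $2/e$ in every dimension.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,g,J)$ be a connected, complete K\"ahler manifold of complex dimension $n\geq1$, with K\"ahler form $\omega$ and scalar curvature $S_g$. It is a \emph{K\"ahler-Ricci shrinker} if
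$${\rm Ric}(g)+\nabla^2f=g$$
for a smooth function $f$. We fix the additive constant in $f$ by
\begin{align}\label{normalize}
S_g+|\nabla f|^2=2(f+n).
\end{align}
The \emph{Gaussian density} of $X$ (cf. \cite{CHI}) is
$$\Theta(X)=(2\pi e)^{-n}\int_Xe^{-f}\,dv_g.$$
Its logarithm is Perelman's entropy. Shrinkers model finite time singularities of the K\"ahler-Ricci flow, and the density is the basic invariant by which these models are ordered. The simplest examples are the products $\mathbb{CP}^k\times\mathbb C^{n-k}$ of a Fubini-Study metric and a flat metric. Their densities
$$\Theta_k=\frac{(k+1)^k}{k!\,e^k}$$
decrease strictly with $k$, starting from $\Theta_0=1$, $\Theta_1=2/e$ and $\Theta_2=9/(2e^2)$.

If $f$ is constant, then $X$ is a K\"ahler-Einstein Fano manifold and $\Theta(X)=e^{-n}(-K_X)^n/n!$. For this case Fujita \cite{Fuj} found the optimal bound:
\begin{theo}\label{fujita}
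An $n$-dimensional K\"ahler-Einstein Fano manifold satisfies $(-K_X)^n\leq(n+1)^n$, with equality only for $\mathbb{CP}^n$.
\end{theo}
Berman-Berndtsson \cite{BB} had earlier obtained this inequality in the presence of suitable symmetries, and Li-Miao \cite{LM} have since determined the second largest volume. These results do not cover compact solitons, whose degree can exceed $(n+1)^n$. For instance, the toric fourfold $\mathbb P_{\mathbb{CP}^3}(\mathcal O\oplus\mathcal O(3))$ has degree $800$ and carries a soliton by \cite{WZ}.

For general shrinkers, $\Theta\leq1$ (cf. \cite{CN,Yok}), and Yokota \cite{Yok} showed that a non-flat one has $\Theta\leq1-\epsilon_n$ for an unspecified $\epsilon_n>0$. Cao-Hamilton-Ilmanen \cite{CHI} tabulated the densities of the examples known in real dimension four, and K\"ahler-Ricci shrinker surfaces are now classified (cf. \cite{BCCD,LW}). In higher dimensions, Sun-Zhang \cite{SZ} showed that every K\"ahler-Ricci shrinker is a Fano fibration and introduced the weighted volume, the algebraic counterpart of $\Theta$. This theory is developed further in \cite{HMQWZ,FW}. To our knowledge, two basic questions have remained open. Does $\mathbb{CP}^n$ have the largest density among compact K\"ahler-Ricci shrinkers? Which non-flat K\"ahler-Ricci shrinker has the largest density? We answer both by means of the following result.

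\begin{theo}\label{main-thm}
Let $X$ be a K\"ahler-Ricci shrinker of dimension $n$. Suppose that $H_{2k}(X,\mathbb R)\neq0$, as is the case when $X$ contains a compact analytic subvariety of dimension $k$. Then
$$\Theta(X)\leq\Theta_k.$$
Equality holds if and only if $X$ is holomorphically isometric to $\mathbb{CP}^k\times\mathbb C^{n-k}$.
\end{theo}
The case $k=n$ extends Theorem \ref{fujita} to all compact K\"ahler-Ricci solitons.
\begin{rem}
The K\"ahler condition cannot be dropped. The round sphere $S^4$ has $H_4\neq0$ and density $6/e^2$, which is larger than both $\Theta_1$ and $\Theta_2$. All shrinkers in this paper are smooth, and we make no claim about singular ones.
\end{rem}

The method has a parallel in the finiteness theorem of Y. Li and Z. Li \cite{LL} for K\"ahler-Einstein compactifications of a semisimple group. They label each moment polytope by an integer and compare the polytope, along rays from the origin, with a cone carrying a homogeneous weight. The barycenter condition then fails when the label is large. A shrinker need not have a moment polytope. In its place we use the leading exponents of anticanonical sections at a critical point of $f$, and our label counts the non-positive eigenvalues of $\nabla^2f$ there. In the corresponding directions the soliton weight is non-decreasing along rays, and this makes a sharp cone comparison possible.

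Theorem \ref{main-thm} is proved in Sections 3-4. In Section 5 we deduce the sharp form of Yokota's gap theorem in the K\"ahler case:
\begin{theo}\label{gap-thm}
Every non-flat K\"ahler-Ricci shrinker satisfies $\Theta(X)\leq2/e$. Equality holds only for $\mathbb{CP}^1\times\mathbb C^{n-1}$.
\end{theo}

\section{Preliminary}

\subsection{The soliton potential}
By \cite{Chen}, $S_g\geq0$. Hence
\begin{align}\label{gradient}
|\nabla f|^2\leq2(f+n).
\end{align}
By \cite{CZ}, $f$ is proper. In particular $\nabla f$ is a complete vector field. Put
$$d\mu=(2\pi)^{-n}e^{-f}dv_g,\qquad W=\mu(X)=e^n\,\Theta(X).$$
The trace of the soliton equation and \eqref{normalize} give
\begin{align}\label{divergence}
{\rm div}_\mu\nabla f=\Delta f-|\nabla f|^2=-2f.
\end{align}

Since $\nabla^2f$ is $J$-invariant, $\nabla f$ is real holomorphic and $J\nabla f$ is Killing. The flow of $J\nabla f$ fixes the minimum points of $f$, so its closure in the isometry group is a compact torus $T$. This torus acts holomorphically and preserves $f$. At a critical point $p$ of $f$ the action can be linearized. Thus there are holomorphic coordinates centered at $p$, which we call \emph{adapted}, such that
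\begin{align}\label{adapted}
(\nabla f)^{1,0}=\sum_{j=1}^na_jz_j\frac{\partial}{\partial z_j}.
\end{align}
The real numbers $a_j$ are the eigenvalues of the Hermitian form $\nabla^2f(p)$, and $f(p)=-\sum_ja_j$ by \eqref{divergence}. It follows that $f$ is a Morse-Bott function with even indices, whose critical components are compact complex submanifolds.

\begin{lem}\label{constant}
Every $T$-invariant holomorphic function on $X$ is constant.
\end{lem}
\begin{proof}
Such a function is constant on a component $Z$ of the minimum set of $f$, because $Z$ is compact. At a point of $Z$ all $a_j$ are non-negative. So an invariant power series involves only the coordinates with $a_j=0$, and these are coordinates along $Z$.
\end{proof}

\subsection{Anticanonical sections}
The measure $\mu$ is a Hermitian metric on $L=K_X^{-1}$, and its curvature is ${\rm Ric}(\omega)+\sqrt{-1}\partial\bar\partial f=\omega$. For $m\geq1$, let $\mathcal H_m$ be the Hilbert space of holomorphic sections $s$ of $L^{m-1}$ with
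$$\|s\|^2=\int_X|s|^2d\mu<\infty.$$
We say that a holomorphic section $s$ of $L^{m-1}$ has \emph{weight} $\lambda\in\mathbb R$ if its Lie derivative along $\nabla f$ equals $m\lambda s$. The unitary action of $T$ splits $\mathcal H_m$ into orthogonal weight spaces.

\begin{lem}\label{concentration}
A holomorphic section $s$ of $L^{m-1}$ of weight $\lambda$ lies in $\mathcal H_m$, and
\begin{align}\label{variance}
\int_X(f-\lambda)|s|^2d\mu=0,\qquad\int_X(f-\lambda)^2|s|^2d\mu\leq\frac{\lambda+n}{m}\|s\|^2.
\end{align}
In particular, taking $m=1$ and $s=1$, we have $W<\infty$ and $\int_Xf\,d\mu=0$.
\end{lem}
\begin{proof}
By \eqref{divergence}, ${\rm div}_\mu(|s|^2\nabla f)=2m(\lambda-f)|s|^2$. So for smooth $G$ with $G(f)$ compactly supported,
\begin{align}\label{parts}
2m\int_X(f-\lambda)G(f)|s|^2d\mu=\int_XG'(f)|\nabla f|^2|s|^2d\mu.
\end{align}
Let $\chi$ be a smooth non-increasing function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $G(t)=\chi(t/j)$ the right side is non-positive. As $\{f\leq\lambda\}$ is compact, letting $j\to\infty$ shows that $(1+|f|)|s|^2$ is integrable. By \eqref{gradient}, $G'(f)|\nabla f|^2$ is bounded uniformly in $j$ and supported in $\{f\geq j\}$. So the right side tends to $0$, which gives the first formula. For the second, take $G(t)=(t-\lambda)\chi(t/j)$ with $j>|\lambda|$. Then $G'\leq1$, and we conclude by \eqref{gradient} and the first formula.
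\end{proof}

Let $\{s_i\}$ be an orthonormal basis of $\mathcal H_m$ in which $s_i$ has weight $\lambda_i$, and put $B_m=\sum_i|s_i|^2$. By \eqref{variance}, $\lambda_i\geq\min f\geq-n$. The Bergman kernel expansion on complete manifolds \cite[Theorem 6.1.1]{MM} gives
\begin{align}\label{bergman}
m^{-n}B_m\longrightarrow e^f\quad\text{uniformly on compact sets}.
\end{align}
We apply that theorem to $L$, twisted by the trivial bundle with metric $e^{-f}$. It requires the curvature of $L$ to be uniformly positive and ${\rm Ric}(\omega)+\sqrt{-1}\partial\bar\partial f$ to be bounded below. Both forms equal $\omega$ here.

By \eqref{variance}, all sections of a given weight have half of their mass in a fixed compact set. Since $B_m$ is locally bounded, each weight space has finite dimension. For $R>0$ write $\Lambda_m(R)=\{i\,|\,\lambda_i\leq R\}$. By Chebyshev's inequality,
\begin{align}\label{chebyshev}
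\int_{\{|f-\lambda_i|\leq m^{-1/4}\}}|s_i|^2d\mu\geq1-\frac{R+n}{\sqrt m},\qquad i\in\Lambda_m(R).
\end{align}
Together with \eqref{bergman}, this shows that $\#\Lambda_m(R)=O(m^n)$.

\begin{lem}\label{weyl}
For every continuous function $G$ on $\mathbb R$ with compact support,
$$\lim_{m\to\infty}m^{-n}\sum_iG(\lambda_i)=\int_XG(f)e^fd\mu.$$
\end{lem}
\begin{proof}
Choose $R>0$ so that $G=0$ on $[R-2,\infty)$. By \eqref{bergman}, the right side is the limit of
$$m^{-n}\sum_i\int_XG(f)|s_i|^2d\mu.$$
By \eqref{chebyshev}, the terms with $i\in\Lambda_m(R)$ contribute $m^{-n}\sum_iG(\lambda_i)+o(1)$. It remains to discard the other terms.

By \eqref{variance}, a section $s$ of weight $\lambda>R$ satisfies
$$\int_{\{f<R-1\}}|s|^2d\mu\leq\frac{\lambda+n}{m(\lambda-R+1)^2}\|s\|^2\leq\frac Cm\|s\|^2,$$
with $C$ independent of $\lambda$ and $m$. Different weight spaces remain orthogonal on the $T$-invariant set $\{f<R-1\}$. Hence the final bound holds for every $s$ in the closed span of $\{s_i\,|\,\lambda_i>R\}$. The sub-mean value inequality on balls of radius $m^{-1/2}$ then gives $|s|^2\leq C'm^{n-1}\|s\|^2$ on $\{f\leq R-2\}$. Maximizing over $s$ at each point, we get $\sum_{\lambda_i>R}|s_i|^2\leq C'm^{n-1}$ on this set.
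\end{proof}

\subsection{A barycenter inequality}\label{bary-section}
Fix a critical point $p$ and adapted coordinates. For $x\in\mathbb R^n_+=[0,\infty)^n$ put
$$|x|=\sum_jx_j,\qquad\ell(x)=\sum_ja_j(x_j-1).$$
Expand sections of $L^{m-1}$ at $p$ in the frame $(\partial_{z_1}\wedge\dots\wedge\partial_{z_n})^{m-1}$, and let $\mathbf 1=(1,\dots,1)$. By \eqref{adapted}, if $z^\alpha$ occurs in a section of weight $\lambda$, then
\begin{align}\label{monomial}
\lambda=\ell\Big(\frac{\alpha+\mathbf 1}m\Big).
\end{align}
Order the monomials first by degree and then lexicographically. The \emph{leading exponent} of a non-zero section is the exponent of its smallest monomial. By the Gram-Schmidt process, we can choose the $s_i$ in each weight space with distinct leading exponents $\alpha_i$. By \eqref{monomial}, the points
$$x^{(i)}=\frac{\alpha_i+\mathbf 1}m\in\frac1m\mathbb Z_{>0}^n$$
are then all distinct, and $\lambda_i=\ell(x^{(i)})$. Also, $s_i$ vanishes at $p$ to order $|\alpha_i|$.

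The next lemma says, up to truncation, that the barycenter of these points with respect to the weight $e^{-\ell}$ has coordinate sum at most $n$. For compact $X$ it is an instance of the weighted K-semistability of solitons (cf. \cite{BWN}), tested on the blow-up of a point as in \cite{Fuj}. The proof combines Berndtsson's convexity argument \cite{Bern} with a ray of metrics built from a filtration (cf. \cite{WN}). The same combination, on $(\mathbb C^*)^n$, underlies the proof of Ehrhart's volume conjecture in \cite{OAI}. We give the details because $X$ may be non-compact and of unbounded curvature.

\begin{lem}\label{barycenter}
Fix $R,M>0$ and put $b_i=\min\{|x^{(i)}|,M\}$. Then
$$\limsup_{m\to\infty}\,m^{-n}\sum_{i\in\Lambda_m(R)}b_i\,e^{-\lambda_i}\leq nW.$$
\end{lem}
\begin{proof}
Let $m\geq2$. All sums below are over the finite set $\Lambda_m(R)$. For $\tau\in\mathbb R$ define
$$\psi_\tau=\frac1{m-1}\log\Big(1+\sum e^{m\tau b_i}|s_i|^2\Big),\qquad\mathcal D(\tau)=-\log\int_Xe^{-\psi_\tau}d\mu.$$
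The function $\psi_\tau$ is smooth, non-negative and $T$-invariant. Its derivatives $\dot\psi$ and $\ddot\psi$ in $\tau$ are bounded.

We first show that $\mathcal D$ is convex. Let $\phi$ be a local weight of the metric on $L$, and let $F_i$ be the holomorphic function representing $s_i$. Then
$$\phi+\psi_\tau=\frac1{m-1}\log\Big(e^{(m-1)\phi}+\sum e^{m\tau b_i}|F_i|^2\Big).$$
With $\tau=w+\bar w$, this is plurisubharmonic in $(z,w)$ and strictly so in $z$. Thus $\omega_\tau=\omega+\sqrt{-1}\partial\bar\partial\psi_\tau$ is K\"ahler, and
\begin{align}\label{schur}
\ddot\psi\geq|\bar\partial\dot\psi|^2_{\omega_\tau}.
\end{align}
Let $\nu$ be the probability measure proportional to $e^{-\psi_\tau}\mu$, and let $u=\dot\psi-\int\dot\psi\,d\nu$. The $T$-average of a holomorphic function is constant by Lemma \ref{constant}. Since $u$ is $T$-invariant with mean zero, it is orthogonal to all holomorphic functions in $L^2(\nu)$. So $u$ is the solution of $\bar\partial u=\bar\partial\dot\psi$ of least norm.

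Regard functions as $L$-valued $(n,0)$-forms. H\"ormander's estimate holds for these with respect to any K\"ahler metric, provided the manifold admits some complete K\"ahler metric \cite[Chapter VIII, Theorem 6.1]{Dem}. Applying it with $\omega_\tau$ and using \eqref{schur}, we get
$$\int u^2d\nu\leq\int|\bar\partial\dot\psi|^2_{\omega_\tau}d\nu\leq\int\ddot\psi\,d\nu.$$
Hence $\mathcal D''=\int\ddot\psi\,d\nu-\int u^2d\nu\geq0$.

Next we bound the growth of $\mathcal D$, with $m$ fixed and $\tau$ large. On the ball $\{\sum|z_j|^2\leq e^{-\tau}\}$ we have $|s_i|^2\leq Ce^{-\tau|\alpha_i|}$. Since $mb_i\leq|\alpha_i|+n$, it follows that $\psi_\tau\leq\frac{n\tau}{m-1}+C$ there. The ball has measure at least $C^{-1}e^{-n\tau}$, so
$$\mathcal D(\tau)\leq\frac{mn}{m-1}\tau+C.$$
By convexity, $\mathcal D'(0)\leq\frac{mn}{m-1}$. This means that
$$\int_X\frac{\sum b_i|s_i|^2}{\big(1+\sum|s_i|^2\big)^{m/(m-1)}}\,d\mu\leq n\int_Xe^{-\psi_0}d\mu\leq nW.$$
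Finally let $m\to\infty$. On $\Omega=\{f\leq R+1\}$ the denominator is at most $(1+o(1))m^ne^f$, by \eqref{bergman}. By \eqref{chebyshev},
$$\int_\Omega|s_i|^2e^{-f}d\mu\geq(1-o(1))e^{-\lambda_i}$$
uniformly for $i\in\Lambda_m(R)$. The lemma follows.
\end{proof}

\section{Classification of shrinkers by their critical points}
We begin with an inequality in one variable.
\begin{lem}\label{elementary}
Let $k\geq1$, $\beta\geq0$ and $\rho\in\mathbb R$. Then
$$e^{k+1-\rho}\int_0^\infty(1+\beta)(\rho-r)_+\,e^{-\beta(\rho-r)}\,r^{k-1}dr\leq\frac{(k+1)^k}k.$$
Equality holds if and only if $\beta=0$ and $\rho=k+1$.
\end{lem}
\begin{proof}
We may assume $\rho>0$. Put $\eta=\beta/(1+\beta)\in[0,1)$. For $t>0$,
$$te^{-\eta(t-1)}\leq t^{1-\eta}\leq(1-\eta)t+\eta,$$
and the inequalities are strict if $\eta>0$ and $t\neq1$. Taking $t=(1+\beta)(\rho-r)$ gives
$$(1+\beta)(\rho-r)_+\,e^{-\beta(\rho-r)}\leq e^{-\eta}(\rho+\eta-r)_+.$$
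So, with $\sigma=\rho+\eta$, the left side in the lemma is at most
$$e^{k+1-\sigma}\int_0^\sigma(\sigma-r)r^{k-1}dr=\frac{e^{k+1-\sigma}\sigma^{k+1}}{k(k+1)},$$
and strictly less if $\beta>0$. The last expression has its unique maximum at $\sigma=k+1$.
\end{proof}

We now attach an integer to each shrinker:
$$I(X):=\max_p\,\#\{j\,|\,a_j(p)\leq0\}\in\{0,\dots,n\},$$
where $p$ runs over the critical points of $f$. For example, $I(\mathbb{CP}^k\times\mathbb C^{n-k})=k$.

\begin{prop}\label{topology}
We have $H_j(X,\mathbb R)=0$ for $j>2I(X)$. Moreover, exactly one critical component of $f$ consists of local minima.
\end{prop}
\begin{proof}
The function $f$ is proper, bounded below and Morse-Bott. Each critical component changes the sublevel sets by attaching a disc bundle, whose total space has real dimension $2\#\{j\,|\,a_j\leq0\}$. Hence every sublevel set has the homotopy type of a complex of dimension at most $2I(X)$. This proves the first statement.

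Each component of local minima creates a connected component of the sublevel sets. No index equals $1$, so these never merge. As $X$ is connected, there is only one.
\end{proof}

The smallest value of the label can be analyzed directly.
\begin{prop}\label{I=0}
If $I(X)=0$, then $\Theta(X)\geq1$.
\end{prop}
\begin{proof}
By Proposition \ref{topology}, $f$ has a single critical point $p$, and all $a_j$ are positive. Every flow line of $-\nabla f$ converges to $p$. So the flow extends the adapted coordinates to a biholomorphism $X\cong\mathbb C^n$ under which \eqref{adapted} holds globally. By Lemma \ref{concentration}, every monomial section belongs to $\mathcal H_m$. Thus the $x^{(i)}$ exhaust $\frac1m\mathbb Z^n_{>0}$. By Lemma \ref{weyl}, the measures $f_*(e^f\mu)$ and $\ell_*(dx|_{\mathbb R^n_+})$ coincide. Therefore
$$W=\int_{\mathbb R^n_+}e^{-\ell}dx=\prod_j\frac{e^{a_j}}{a_j}\geq e^n.\qedhere$$
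\end{proof}

\section{Estimate of the density}
Fix a critical point $p$ and keep the notation of Section \ref{bary-section}. Define
$$\Psi(x)=e^{-\ell(x)}\big(\ell(x)+n+1-|x|\big)_+,\qquad x\in\mathbb R^n_+.$$

\begin{prop}\label{integral}
Let $O\subset\mathbb R^n_+$ be an open box, possibly empty, which contains none of the points $x^{(i)}$ once $m$ is large. Then
$$W\leq\int_{\mathbb R^n_+\setminus O}\Psi\,dx.$$
\end{prop}
\begin{proof}
Fix $R>0$ and take $M=R+n+1$ in Lemma \ref{barycenter}. For $i\in\Lambda_m(R)$,
$$\Psi(x^{(i)})\geq e^{-\lambda_i}(\lambda_i+n+1-b_i).$$
Indeed, this is clear if $b_i=|x^{(i)}|$, and otherwise the right side is non-positive. Since $\lambda_i+n+1>0$, Lemmas \ref{weyl} and \ref{barycenter} give
$$\liminf_{m\to\infty}\,m^{-n}\sum_{i\in\Lambda_m(R)}\Psi(x^{(i)})\geq\int_{\{f<R\}}(f+n+1)\,d\mu-nW.$$
The non-zero terms on the left come from distinct points of $\frac1m\mathbb Z^n_{>0}$ in the bounded set $\{|x|\leq M\}\setminus O$. By convergence of Riemann sums, the left side is at most $\int_{\mathbb R^n_+\setminus O}\Psi\,dx$. As $R\to\infty$, the right side tends to $W$, because $\int_Xf\,d\mu=0$.
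\end{proof}

The next step is the comparison with a cone, analogous to \cite[Proposition 4.1]{LL}.
\begin{prop}\label{cone}
Let $0\leq k\leq n$, and suppose that $a_1,\dots,a_k\leq0$. Then
$$\int_{\mathbb R^n_+}\Psi\,dx\leq e^n\Theta_k.$$
Equality forces $a_1=\dots=a_k=0$ and $a_{k+1}=\dots=a_n=1$.
\end{prop}
\begin{proof}
Write $x=(x',x'')\in\mathbb R^k_+\times\mathbb R_+^{n-k}$, and put
$$y=|x''|-(n-k),\qquad v=\ell(0,x'')-y.$$
Note that $\int e^{-y}dx''=e^{n-k}$. If $k=0$, then $\Psi=e^{-y}e^{-v}(1+v)_+\leq e^{-y}$, with equality only where $v=0$. This settles that case.

Let $k\geq1$. We parametrize $x'=r\theta$, where $r\geq0$ and $\theta$ lies in the simplex $\{\theta\in\mathbb R^k_+\,|\,|\theta|=1\}$. Then $dx'=r^{k-1}dr\,d\theta$, and the simplex has measure $1/(k-1)!$. For fixed $\theta$ and $x''$, put
$$\beta=-\sum_{j\leq k}a_j\theta_j\geq0,\qquad\rho=\frac{v+k+1}{1+\beta}.$$
Along this ray $\ell=y+v-\beta r$. Hence
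\begin{align*}
\ell+n+1-|x|&=(1+\beta)(\rho-r),\\
-\ell&=-y+(k+1-\rho)-\beta(\rho-r).
\end{align*}
By Lemma \ref{elementary},
$$\int_0^\infty\Psi\,r^{k-1}dr\leq e^{-y}\,\frac{(k+1)^k}k.$$
Integrating over $\theta$ and $x''$ gives the bound $e^{n-k}(k+1)^k/k!=e^n\Theta_k$.

If equality holds, then $\beta=0$ and $v=0$ for almost all $(\theta,x'')$. The first condition gives $a_j=0$ for $j\leq k$. The second then reads $\sum_{j>k}(a_j-1)(x_j-1)=0$, so $a_j=1$ for $j>k$.
\end{proof}

These two propositions show that
\begin{align}\label{label-bound}
\Theta(X)\leq\Theta_{I(X)}.
\end{align}
We turn to the case of equality.

\begin{prop}\label{rigidity}
Suppose that $I(X)=k$ and $\Theta(X)=\Theta_k$. Then $X$ is holomorphically isometric to $\mathbb{CP}^k\times\mathbb C^{n-k}$.
\end{prop}
\begin{proof}
Take a critical point with $k$ non-positive eigenvalues. By Propositions \ref{integral} and \ref{cone}, it has $k$ eigenvalues $0$ and $n-k$ eigenvalues $1$. By Proposition \ref{topology}, its critical component $Z$ is the minimum set of $f$. Thus $\dim Z=k$ and $\min f=-(n-k)$, and the eigenvalues are the same at every point of $Z$. If $k=n$, then $f$ is constant, and we conclude by Theorem \ref{fujita} and the uniqueness of K\"ahler-Einstein metrics \cite{BM}. So assume $k<n$.

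\emph{Step 1. There are no critical points outside $Z$.} Suppose otherwise. Let $c>\min f$ be the next critical value and $q$ a critical point at that level. Take adapted coordinates $w$ at $q$, with eigenvalues $d_1,\dots,d_n$. At least one of them is negative. Choose $o\neq q$ near $q$ on the corresponding coordinate axis. Then $f(o)<c$, so the flow line of $-\nabla f$ through $o$ converges to a point $p\in Z$. In adapted coordinates at $p$ this flow is $(z',z'')\mapsto(z',e^{-t}z'')$. After a linear change of $z''$, the end of our flow line lies on the $z_n$-axis.

Let $s\in\mathcal H_m$ have weight $\lambda\geq c+1$, where $m\geq2|c|$. We apply \eqref{monomial} at $q$, where $c=-\sum_jd_j$. Each monomial $w^\gamma$ of $s$ satisfies
$$\sum_jd_j\gamma_j=m(\lambda-c)+c\geq\frac m2.$$
Hence $\sum_{d_j>0}\gamma_j\geq\epsilon m$, where $\epsilon=1/(2\max\{1,d_1,\dots,d_n\})$. So $s$ vanishes to order at least $\epsilon m$ at $o$. The flow only rescales $s$, so the same holds along the whole flow line. By the identity theorem, it holds along the $z_n$-axis near $p$. Thus each monomial $z^\alpha$ of $s$ has $\alpha_1+\dots+\alpha_{n-1}\geq\epsilon m$.

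It follows that, for large $m$, the points $x^{(i)}$ attached to $p$ avoid the set
$$\{x\in\mathbb R^n_+\,|\,\ell(x)>c+1,\ x_1+\dots+x_{n-1}<\epsilon\}.$$
Since $\ell(x)=|x''|-(n-k)$, this set contains a non-empty open box $O$. On $O$ we have $\Psi=e^{-\ell}(k+1-|x'|)>0$. Propositions \ref{integral} and \ref{cone} now give $W<e^n\Theta_k$, a contradiction.

\emph{Step 2. $X$ is biholomorphic to $Z\times\mathbb C^{n-k}$.} The time $2\pi$ map of $J\nabla f$ is an isometry fixing a point of $Z$ with identity differential, so it is the identity. Hence $\nabla f$ and $J\nabla f$ generate a $\mathbb C^*$-action, which by Step 1 contracts $X$ onto $Z$. Adapted charts along $Z$ extend by this action. Their transition maps commute with scalar multiplication in $z''$, so they are linear in $z''$. Thus $X$ is equivariantly biholomorphic to the total space of the normal bundle $N$ of $Z$. We must show that $N$ is trivial, and may assume $k\geq1$.

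The circle acts freely on $X\setminus Z$, with moment map $t=f+n-k$. For every $t>0$ the K\"ahler quotient is the bundle $\mathbb P(N)$ of lines in $N$. Let $H=c_1(\mathcal O_{\mathbb P(N)}(1))$, and write $L$ also for the pull-back of $c_1(L|_Z)$. By the Duistermaat-Heckman theorem \cite{DH}, the reduced K\"ahler class is $2\pi(L+tH)$, and
$$t_*(e^f\mu)=\frac{(L+tH)^{n-1}}{(n-1)!}\,dt=\sum_{j=0}^kc_j\,t^{n-k-1+j}\,dt,$$
where $c_j$ is a positive multiple of $L^{k-j}\cdot H^{n-k-1+j}$. Letting $t\to\infty$ shows that $H$ is nef. Hence $N^*$ is nef and all $c_j$ are non-negative. The identity $\int_Xf\,d\mu=0$ becomes
$$\sum_{j=0}^kj\,(n-k-1+j)!\,c_j=0.$$
So $c_1=0$, which means that $\det N^*$ has degree zero with respect to the ample bundle $L|_Z$. Being nef, $\det N^*$ is numerically trivial. By adjunction $Z$ is Fano, so it is simply connected and $H^1(Z,\mathcal O_Z)=0$. By \cite[Theorem 1.18]{DPS}, a nef bundle with numerically trivial determinant has a filtration by subbundles with Hermitian flat quotients. On $Z$ these quotients are trivial and the extensions split. So $N$ is trivial.

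\emph{Step 3. The metric splits.} The coordinates $u_1,\dots,u_{n-k}$ on the factor $\mathbb C^{n-k}$ are holomorphic functions of weight $1$. They lie in $L^2(\mu)$ by Lemma \ref{concentration}. Let $u$ be the real or imaginary part of one of them, and put $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$. Then $\Delta_fu=-u$, and integration by parts with a cut-off function gives $\nabla u\in L^2(\mu)$. We now argue as in \cite{ChZ}. The weighted Bochner formula and the soliton equation give
$$\tfrac12\Delta_f|\nabla u|^2=|\nabla^2u|^2.$$
For any compactly supported function $\chi$, it follows that
$$\int_X\chi^2|\nabla^2u|^2d\mu\leq4\int_X|\nabla\chi|^2|\nabla u|^2d\mu.$$
By completeness, $\nabla^2u=0$. So the forms $du_j$ are parallel, and $X$ is the K\"ahler product of $Z=\{u_1=\dots=u_{n-k}=0\}$ and a flat $\mathbb C^{n-k}$.

Since $\nabla^2f$ vanishes on $TZ$, the factor $Z$ is K\"ahler-Einstein. Hence $\Theta(X)=e^{-k}(-K_Z)^k/k!$, and so $(-K_Z)^k=(k+1)^k$. By Theorem \ref{fujita} and \cite{BM}, $Z$ is $\mathbb{CP}^k$ with a Fubini-Study metric.
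\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
A compact subvariety of dimension $k$ has non-zero class in $H_{2k}(X,\mathbb R)$, because $\omega^k$ has positive integral over it. If $H_{2k}(X,\mathbb R)\neq0$, then $I(X)\geq k$ by Proposition \ref{topology}. We have $\Theta_j/\Theta_{j-1}=(1+1/j)^j/e<1$ for $j\geq1$. So \eqref{label-bound} gives
$$\Theta(X)\leq\Theta_{I(X)}\leq\Theta_k.$$
If equality holds, then $I(X)=k$ and Proposition \ref{rigidity} applies. Conversely, $\mathbb{CP}^k\times\mathbb C^{n-k}$ has density $\Theta_k$.
\end{proof}

\section{Application to gap and finiteness theorems}
\subsection{The sharp gap}
\begin{proof}[Proof of Theorem \ref{gap-thm}]
If $I(X)=0$, then $\Theta(X)=1$ by Proposition \ref{I=0} and \eqref{label-bound}, so $X$ is flat by Proposition \ref{rigidity}. A non-flat shrinker therefore has $I(X)\geq1$, and \eqref{label-bound} gives $\Theta(X)\leq\Theta_1=2/e$. In the case of equality $I(X)=1$, and $X=\mathbb{CP}^1\times\mathbb C^{n-1}$ by Proposition \ref{rigidity}.
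\end{proof}

\subsection{Finiteness across all dimensions}
The bound \eqref{label-bound} does not involve $n$. A lower bound on the density thus controls the label independently of the dimension.
\begin{coro}
Let $\epsilon>0$.
\begin{itemize}
\item[(1)] If a K\"ahler-Ricci shrinker has $\Theta(X)\geq\epsilon$, then $H_j(X,\mathbb R)=0$ for all $j\geq e^2/(\pi\epsilon^2)-2$.
\item[(2)] The compact K\"ahler-Ricci shrinkers with $\Theta(X)\geq\epsilon$, in all dimensions together, belong to finitely many deformation families of complex manifolds.
\end{itemize}
\end{coro}
\begin{proof}
Stirling's formula gives $\Theta_k<e/\sqrt{2\pi(k+1)}$. By \eqref{label-bound},
$$2I(X)<\frac{e^2}{\pi\epsilon^2}-2,$$
and (1) follows from Proposition \ref{topology}. A compact shrinker is a Fano manifold with $H_{2n}(X,\mathbb R)\neq0$, so (1) bounds its dimension. Fano manifolds of a given dimension form finitely many deformation families \cite{KMM}. This proves (2).
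\end{proof}

\begin{thebibliography}{99}
\bibitem{BCCD} R. Bamler, C. Cifarelli, R. Conlon and A. Deruelle, \textit{A new complete two-dimensional shrinking gradient K\"ahler-Ricci soliton}, Geom. Funct. Anal., \textbf{34} (2024), 377-392.

\bibitem{BM} S. Bando and T. Mabuchi, \textit{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math., \textbf{10} (1987), 11-40.

\bibitem{BB} R. Berman and B. Berndtsson, \textit{The volume of K\"ahler-Einstein Fano varieties and convex bodies}, J. Reine Angew. Math., \textbf{723} (2017), 127-152.

\bibitem{BWN} R. Berman and D. Witt Nystr\"om, \textit{Complex optimal transport and the pluripotential theory of K\"ahler-Ricci solitons}, arXiv:1401.8264.

\bibitem{Bern} B. Berndtsson, \textit{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math., \textbf{200} (2015), 149-200.

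\bibitem{CHI} H.-D. Cao, R. Hamilton and T. Ilmanen, \textit{Gaussian densities and stability for some Ricci solitons}, arXiv:math/0404165.

\bibitem{CZ} H.-D. Cao and D. Zhou, \textit{On complete gradient shrinking Ricci solitons}, J. Differential Geom., \textbf{85} (2010), 175-185.

\bibitem{CN} J. Carrillo and L. Ni, \textit{Sharp logarithmic Sobolev inequalities on gradient solitons and applications}, Comm. Anal. Geom., \textbf{17} (2009), 721-753.

\bibitem{Chen} B.-L. Chen, \textit{Strong uniqueness of the Ricci flow}, J. Differential Geom., \textbf{82} (2009), 363-382.

\bibitem{ChZ} X. Cheng and D. Zhou, \textit{Eigenvalues of the drifted Laplacian on complete metric measure spaces}, Commun. Contemp. Math., \textbf{19} (2017), 1650001.

\bibitem{Dem} J.-P. Demailly, \textit{Complex analytic and differential geometry}, online book, 2012.

\bibitem{DPS} J.-P. Demailly, T. Peternell and M. Schneider, \textit{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom., \textbf{3} (1994), 295-345.

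\bibitem{DH} J. Duistermaat and G. Heckman, \textit{On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math., \textbf{69} (1982), 259-268.

\bibitem{FW} Z. Fan and L. Wang, \textit{Boundedness of Fano fibration germs}, arXiv:2612.45932.

\bibitem{Fuj} K. Fujita, \textit{Optimal bounds for the volumes of K\"ahler-Einstein Fano manifolds}, Amer. J. Math., \textbf{140} (2018), 391-414.

\bibitem{HMQWZ} J. Han, M. Miao, L. Qi, L. Wang and T. Zhang, \textit{Stable degenerations of log Fano fibration germs}, arXiv:2603.09269.

\bibitem{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \textit{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom., \textbf{36} (1992), 765-779.

\bibitem{LM} C. Li and M. Miao, \textit{On the volume of K-semistable Fano manifolds}, preprint, 2025.

\bibitem{LL} Yan Li and ZhenYe Li, \textit{Finiteness of $\mathbb Q$-Fano compactifications of semisimple group with K\"ahler-Einstein metrics}, arXiv:2006.01998.

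\bibitem{LW} Yu Li and B. Wang, \textit{On K\"ahler Ricci shrinker surfaces}, arXiv:2301.09784.

\bibitem{MM} X. Ma and G. Marinescu, \textit{Holomorphic Morse inequalities and Bergman kernels}, Progress in Mathematics, \textbf{254}, Birkh\"auser, 2007.

\bibitem{OAI} OpenAI, \textit{Ten advances in mathematics and theoretical computer science}, chapter on Ehrhart's volume conjecture, preprint, 2026.

\bibitem{SZ} S. Sun and J. Zhang, \textit{K\"ahler-Ricci shrinkers and Fano fibrations}, arXiv:2410.09661.

\bibitem{WZ} X.-J. Wang and X. Zhu, \textit{K\"ahler-Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math., \textbf{188} (2004), 87-103.

\bibitem{WN} D. Witt Nystr\"om, \textit{Test configurations and Okounkov bodies}, Compos. Math., \textbf{148} (2012), 1736-1756.

\bibitem{Yok} T. Yokota, \textit{Perelman's reduced volume and a gap theorem for the Ricci flow}, Comm. Anal. Geom., \textbf{17} (2009), 227-263; addendum, \textbf{20} (2012), 949-955.
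\end{thebibliography}
\end{document}
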